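# Length-Limited Source Coding in Linear Expected Time, and Quadratic Lower Bounds for Convex Penalties

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Huffman code for $n$ sorted weights can be built in linear time. No such bound has been known when codeword lengths are limited to $L$ bits: Package-Merge takes $O(nL)$ time, and the best previous general bound is $O(n\log L)$. We give a randomized algorithm that always returns an optimal length-limited binary code and uses $O(n)$ expected time and $O(n)$ space, for every $L$ and arbitrary real weights. The algorithm reduces the problem to a parametric shortest path problem on the nodes of the ordinary Huffman tree, which it solves by a new form of prune-and-search. We also show that general convex penalties behave differently. For generalized quasiarithmetic convex penalties, $\Omega(n^2)$ evaluations of the cost function are necessary, so Baer's quadratic algorithm is optimal. For Campbell's convex penalties, a strongly subquadratic algorithm in the unit-cost arithmetic model would give one for Orthogonal Vectors in that model.

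## I. Introduction

Huffman's algorithm [1] finds a prefix code of least mean length, and on sorted input it runs in linear time [2]. Applications often call for another objective, most commonly because a decoder cannot handle long codewords. This paper asks whether such objectives make the coding problem harder.

We consider $n\ge2$ symbols with weights $0<p_1\le\dots\le p_n$, whose sum $W$ need not be $1$. Positive integers $l_1,\dots,l_n$ are the lengths of a binary prefix code exactly when $\sum_i2^{-l_i}\le1$. Campbell's *quasiarithmetic* problem [3] amounts to minimizing
$$\sum_i p_i\varphi(l_i)$$
over such lengths, for an increasing cost function $\varphi$. Baer [4] also considered *generalized quasiarithmetic* penalties $\sum_if(l_i,p_i)$. These are *differentially monotonic* if $f(l,p)-f(l-1,p)$ increases with $p$. He showed that every convex, differentially monotonic penalty can be minimized in $O(nL)$ time, where $L<n$ bounds the codeword lengths.

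As in that work, arithmetic operations and comparisons have unit cost. So does drawing a uniformly random index. The output is the list of lengths.

Section II reviews particular penalties and earlier algorithms. In Section III we relate length-limited codes to Huffman codes for modified weights. Section IV introduces graphs that we call ladders and proves the main result, Theorem 3: length-limited coding takes linear expected time. Its central subroutine is analyzed in the Appendix. Section V gives quadratic lower bounds for general convex penalties, and Section VI concludes.

## II. Examples

The exponential cost $\varphi(l)=a^l$, $a>1$, is solved in linear time by a variant of Huffman's algorithm [5]. Quadratic costs arise in minimizing queueing delay [6] and are covered by Baer's algorithm.

The most studied example is the *length-limited* penalty
$$f(l,p)=\begin{cases}pl,&l\le L,\\ \infty,&l>L,\end{cases}\qquad L\ge\lceil\log_2n\rceil .$$
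Its study goes back to Hu and Tan [7] and Garey [8]. Larmore and Przytycka [9] expressed it as a shortest path problem with a prescribed number of edges in a Monge graph; see also [10]. The three bounds after Package-Merge in Table I come from algorithms for arbitrary Monge graphs.

**Table I.** Length-limited coding for sorted real weights

| Algorithm | Time |
|---|---|
| Garey [8] | $O(n^2L)$ |
| Larmore and Hirschberg, Package-Merge [11] | $O(nL)$ |
| Aggarwal, Schieber, and Tokuyama [12] | $O(n\sqrt{L\log n}+n\log n)$ |
| Schieber [13] | $n2^{O(\sqrt{\log L\log\log n})}$ |
| Chi and Lian [14] | $O(n\log L)$ |
| Theorem 3 | $O(n)$ expected |

Linear time was known in special cases, for instance when $L$ is within a constant of the height of the Huffman tree [15]. An approximate method, the WARM-UP algorithm of Milidiú and Laber [16], raises all small weights to a common threshold and then builds a Huffman code. We use that idea as a tool of analysis.

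## III. Properties

### A. Codes as Paths

This subsection recalls known material [9], [10], [12]. Put $S(y)=p_1+\dots+p_y$.

**Definition 1.** The *level graph* has vertices $0,\dots,n-1$. It has an edge $x\to x'$ whenever $x'<x$ and the *load* $y=2x-x'$ is at most $n$. This edge costs $S(y)$. A *complete path* runs from $n-1$ to $0$.

An optimal code has a full tree, and we may assume $l_1\ge\dots\ge l_n$. Let $x_l$ count its internal nodes of depth at least $l$. Then $x_0,x_1,\dots$ is a complete path with $l_1$ edges, and the load $y_l=2x_{l-1}-x_l$ counts the leaves of depth at least $l$. Thus
$$\sum_ip_i\bigl(\varphi(l_i)-\varphi(0)\bigr)=\sum_lc_lS(y_l),\qquad c_l=\varphi(l)-\varphi(l-1).\tag{1}$$

Conversely, given any complete path, set $l_i=|\{l:y_l\ge i\}|$. Then $\sum_ip_il_i$ is the cost of the path, and
$$\sum_i(1-2^{-l_i})\ge\sum_ly_l2^{-l}=n-1,$$
which is the Kraft inequality. Length-limited coding therefore asks for a cheapest complete path with at most $L$ edges.

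Add a *charge* $\lambda\ge0$ to every edge. Let $F(\lambda)$ be the least charged cost of a complete path, and $K(\lambda)$ the fewest edges on a path attaining it. The function $F$ is concave and piecewise linear, with right derivative $K$. Also $K(nW)=\lceil\log_2n\rceil$, since every uncharged path costs less than $nW$. We write $\lambda-$ for a value just below $\lambda$.

Because $S$ is convex, the costs are Monge. For $\lambda\le nW$, missing edges can be supplied by setting $p_i=2n^2W$ for $i>n$. Unconstrained shortest paths in Monge graphs take $O(n)$ time [17]. Perturbing $\lambda$ symbolically, we thus obtain $F(\lambda)$ and shortest paths with $K(\lambda)$ and $K(\lambda-)$ edges in $O(n)$ time.

We will also *splice* paths. Let $(u_0,\dots,u_a)$ and $(v_0,\dots,v_b)$ be complete, and let $1\le j\le b-a$. Take the least $i$ with $u_{i+1}\le v_{i+j+1}$. Then $i\le a-1$ and $u_i>v_{i+j}$. The paths
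$$(u_0,\dots,u_i,v_{i+j+1},\dots,v_b),\qquad(v_0,\dots,v_{i+j},u_{i+1},\dots,u_a)\tag{2}$$
have $b-j$ and $a+j$ edges. The two discarded edges have loads $y^+=2u_i-u_{i+1}$ and $y^-=2v_{i+j}-v_{i+j+1}$. The new edges have loads $y^-+\eta$ and $y^+-\eta$, respectively, where $0<\eta\le y^+-y^-$. By convexity, splicing two shortest paths gives two shortest paths.

If $K(0)\le L$ the problem is solved. Otherwise it suffices to find
$$\lambda^*=\min\{\lambda:K(\lambda)\le L\}.\tag{3}$$
Splicing at $\lambda^*$ gives a shortest path with exactly $L$ edges. Since $\lambda^*\ge0$, no path with at most $L$ edges has smaller uncharged cost.

### B. Raising the Light Weights

The *Huffman list* $H_1\le\dots\le H_{2n-1}$ consists of the leaves $p_i$ and the *packages* $H_{2a-1}+H_{2a}$, $1\le a<n$, with leaves first in case of ties. Let $\gamma(k)$ be the number of packages among its first $k$ items, and $G(k)$ the sum of these items. Then $2\gamma(k)<k$ for $k\ge1$. The first $a$ packages sum to $G(2a)$, so
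$$G(k)=\min_a\{G(2a)+S(k-a)\},\tag{4}$$
and $\gamma(k)$ is the least minimizer. (This description also appears in [18].)

By induction, the distance from $x$ to $0$ in the uncharged level graph is $G(2x)$. Since $\gamma$ is nondecreasing, the *Huffman path* $x\to\gamma(2x)\to\cdots$ has the fewest edges among shortest paths.

Given $\lambda\ge0$, define $t\ge p_1$, $m$, and $r$ by
$$\sum_i\max(t-p_i,0)=\lambda,\qquad m=|\{i:p_i\le t\}|,\qquad r=\lfloor\log_2m\rfloor .$$
Thus $mt=\lambda+S(m)$. Hats will refer to the *raised weights* $\hat p_i=\max(p_i,t)$. We have $\hat S(y)=ty$ for $y\le m$, and
$$\hat S(y)\le S(y)+\lambda,\quad\text{with equality for }y\ge m.\tag{5}$$

Induction on $k$ gives $\hat H_k\ge H_k$. Each raised package weighs at least $2t$, so it comes after the $m$ leaves of weight $t$. It also comes after every leaf that preceded the original package of the same index. Hence $\hat\gamma\le\gamma$, and every edge but the last of a raised Huffman path has load at least $m$.

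Let $\Gamma(k)=2\hat\gamma(k)$, and let $d(k)$ be the least $i$ with $\Gamma^i(k)=0$. Since $\Gamma$ is nondecreasing and $\Gamma(k+1)\le k$, we have $d(k)\le d(k+1)\le d(k)+1$.

**Lemma 1.** $d(2n-2)-1\le K(\lambda)\le d(2n-2)$.

*Proof.* Write $d=d(2n-2)$ and $K=K(\lambda)$. Take the complete raised Huffman path, which is shortest for $\hat S$, and a $K$-edge path shortest for $S+\lambda$. If the claim fails, splice them with $j=1$. Price each new path by the cost function belonging to its final portion. By (5), the initial portions do not become more expensive.

Suppose $K>d$. The two new edges cost no more than the discarded ones, because
$$S(y^-+\eta)-S(y^-)\le\hat S(y^+)-\hat S(y^+-\eta).$$
Both new paths are therefore shortest. The one priced by $S+\lambda$ has $K-1$ edges, a contradiction.

Suppose $d\ge K+2$. The discarded edge of the Huffman path is then not its last, so $y^-\ge m$. The two cost functions agree on all four loads, and convexity applies. We obtain a shortest path for $\hat S$ with $d-1$ edges, again a contradiction. ∎

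### C. Interlacing of the Two Lists

Let $N(v)$ count the items of $H$ of weight at most $v$. Let $b$ be the least integer with $2b-1>N(2mt)$. Define $z=z(\lambda)$ as the position of package $b$ in $H$ if $b\le n-2$, and as $2n-2$ otherwise. Above this position, raising the weights shifts the list by at most one place.

**Lemma 2.** We have $d(z)\le r+11$. If $z<2n-2$, then also $d(2\gamma(z))\ge r+1$, and
$$\hat H_k\le H_{k+1},\qquad k-\gamma(k)\ge m\qquad(z\le k\le2n-2).\tag{6}$$

*Proof.* A package weighs at most $v$ if both its children weigh at most $v/2$, and only if the lighter child does. So
$$|2\gamma(N(v))-N(v/2)|\le1,\tag{7}$$
and the same holds for the raised list.

Let $\delta(v)=N(v)-\hat N(v)\ge0$. For $v<t$, the items counted by $N(v)$ form a forest with at most $m$ leaves, so $\delta(v)\le2m$. For $v\ge t$, the two counts include equally many leaves, and (7) gives $\delta(v)\le\delta(v/2)/2+1$. Iterating gives $\delta(v)<2+2mt/v$. Hence
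$$\delta(v)\le2\quad\text{for }v\ge2mt.\tag{8}$$

Suppose $z<2n-2$. By (8), $\hat H_{j-2}\le H_j$ for $j\ge2b-1$. So for $a\ge b$, raised package $a-1$ weighs no more than original package $a$. For $j\ge z$ we have $\gamma(j)\ge b$ and $H_j>t$. The raised list thus has at least $\gamma(j)-1$ packages and $j-\gamma(j)$ leaves of weight at most $H_j$. This gives $\hat H_{j-1}\le H_j$, and $H_j>t$ gives $j-\gamma(j)\ge m$. So (6) holds.

It remains to bound $d$. The map $\Gamma$ is 2-Lipschitz, so (7) implies
$$|\Gamma^i(\hat N(v))-\hat N(v/2^i)|\le2^i-1.$$
Take $i=r$. For $v=mt$ we get $\Gamma^r(\hat N(v))\ge m-2^r+1>0$. For $v=mt/2$ we get $\Gamma^r(\hat N(v))<m$, and the first $m$ raised items are leaves. Therefore
$$d(\hat N(mt/2))\le r+1\le d(\hat N(mt)).$$
If $z<2n-2$, then $2\gamma(z)=2b>\hat N(mt)$, which gives the lower bound.

For the upper bound, (7) also implies $\Gamma^2(\hat N(v))\le\hat N(v/2)$, so $d(\hat N(2mt))\le r+5$. By (8), $2b\le\hat N(2mt)+5$, so $d(k)\le r+10$ at every position $k\le2b$. Finally, $\Gamma(z)\le2\gamma(z)\le2b$. ∎

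## IV. Algorithms

### A. Ladder Notation

**Definition 2.** A *ladder* has vertices $0,1,2,\dots$, finite in number, and a nondecreasing map $g$ with $0\le g(k)<k$ for $k\ge1$. Each vertex $k\ge1$ has a *step* $k\to k-1$, a *link* $k\to g(k)$, or both. It is *open* if it has both and *closed* otherwise. Edges have real costs, and each link carries an additional charge $\lambda\in\mathbb R$. A *policy* $\pi$ chooses one edge at each vertex $k\ge1$. The number of links on its path from $k$ to $0$ is $h_\pi(k)$.

**Lemma 3.** For every policy and every $k\ge1$,
$$h_\pi(k-1)\le h_\pi(k)\le h_\pi(g(k))+1.$$

*Proof.* Use induction on $k$. The first link of the path from $k$, if there is one, ends at or below $g(k)$. This gives the second inequality. If $k$ steps, the first is an equality. If $k\ge2$ links, then $h_\pi(k)\ge1+h_\pi(g(k-1))\ge h_\pi(k-1)$. The case $k=1$ is immediate. ∎

Suppose that $v$ is the first vertex at or below $z$ on a path starting at or above $z$. Either $v=z$, or $v=g(k)$ for some $k>z$. So for every policy,
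$$h_\pi(z)-1\le h_\pi(v)\le h_\pi(z).\tag{9}$$

For an open vertex $k$, let $\Phi_k(\lambda)$ be its distance to $0$ via the link minus its distance via the step. Each linear piece of $\Phi_k$ has slope $1+h_\pi(g(k))-h_\pi(k-1)$ for an optimal policy $\pi$. By Lemma 3, $\Phi_k$ is nondecreasing.

**Definition 3.** The *switching value* of an open vertex $k$ is $\sigma(k)=\inf\{\lambda:\Phi_k(\lambda)\ge0\}\in[-\infty,\infty]$. The policy $\pi_\lambda$ steps at $k$ exactly when $\lambda\ge\sigma(k)$. We write $h_\lambda=h_{\pi_\lambda}$ and $h_\lambda(c,z)=h_\lambda(c)-h_\lambda(z)$.

The policy $\pi_\lambda$ is optimal at $\lambda$ and just above it. Its paths are therefore *$\lambda$-minimal*: they are shortest between their endpoints, and have the fewest links among such paths. As the right derivative of a concave function, $h_\lambda(k)$ is nonincreasing in $\lambda$. By $\pi_{\pm\infty}$ we mean the policies for all sufficiently large or small $\lambda$.

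**Lemma 4.** Let $\alpha\le\beta$. A path from $k$ to $v$ whose edges each belong to $\pi_\alpha$ or $\pi_\beta$ has between $h_\beta(k,v)$ and $h_\alpha(k,v)$ links. Moreover,
$$h_\beta(c,z)\le h_\alpha(c,z)+1\qquad(z\le c).\tag{10}$$

*Proof.* Every link of the path belongs to $\pi_\alpha$. It lowers $h_\alpha$ by exactly one and $h_\beta$ by at most one. Every step belongs to $\pi_\beta$. It preserves $h_\beta$ and does not raise $h_\alpha$. Summing gives the first claim. For (10), apply it to a policy path from $c$ to its first vertex at or below $z$, and use (9). ∎

A *descent* is a path from a vertex $k>z$, stopped at its first vertex at or below $z$. Its *entries* are $k$ and the heads of its links. Its *depth* $\ell$ is the number of entries above $z$. It has $\ell-1$ or $\ell$ links, according as its last edge is a step or a link. If it follows $\pi_\lambda$, then (9) gives
$$\ell-1\le h_\lambda(k,z)\le\ell.\tag{11}$$

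The next lemma limits the influence of whatever lies below $z$. Part (a) is analogous to the boundary-release lemma of Chi and Lian [14].

**Lemma 5.** Suppose two ladders have the same edges and costs out of all vertices above $z$. Let $P$ and $Q$ be descents from $k$, one in each ladder.

(a) If both are $\lambda$-minimal, their depths differ by at most one.

(b) Suppose $P$ follows $\pi_\lambda$ and starts with a link, while $Q$ follows $\pi_\mu$ and starts with a step. Then $\ell(P)\ge\ell(Q)$, whatever $\lambda$ and $\mu$ are.

*Proof.* Let $P_i$ and $Q_i$ be the entries reached after $i$ links. Suppose $P_i\ge Q_j>z$. Either $P$ visits $Q_j$ having used exactly $i$ links, or it takes its next link from a vertex above $Q_j$. In the second case $P_{i+1}\ge Q_{j+1}$ whenever $Q_{j+1}$ exists, since $g$ is nondecreasing.

For (a), start from $P_0\ge Q_1$. The first case never occurs, since it would give a shortest path to $Q_{i+1}$ with only $i$ links. So $P_i\ge Q_{i+1}$ as long as $Q_{i+1}>z$, and $\ell(P)\ge\ell(Q)-1$. Now use symmetry.

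For (b), start from $P_1\ge Q_1$. In the first case, both descents reach $Q_i$ with $i$ links. The portion of $Q$ costs no more than that of $P$ at charge $\mu$, and hence at every charge. The step at $k$ would then be optimal at $\lambda$ in the first ladder, contrary to Definition 3. So $P_i\ge Q_i$ as long as $Q_i>z$. ∎

### B. The Switching Problem

A *digest* of a ladder lists, in order, vertex $0$, all open vertices, and possibly some closed ones. For each edge leaving a listed vertex, it stores the next listed vertex on the ensuing forced path, together with the cost and number of links up to there. One pass through a digest computes the distances, $\pi_\lambda$, and $h_\lambda$ at all listed vertices. With lexicographic comparisons this also works at $\lambda-$ and $\pm\infty$. One pass likewise drops closed vertices from the list.

**Theorem 1.** Given a digest with $u$ open and $O(1)$ closed vertices, the switching value of any open vertex can be found in $O(u)$ expected time and $O(u)$ space.

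The proof is in the Appendix. Monotone changes of shortest path trees are familiar from planar graph algorithms such as [19], which process the changes in order at logarithmic cost each. Theorem 1 locates a single change directly.

To *narrow* a ladder to an interval $(\alpha,\beta)$, delete the link of each open vertex with $\sigma\le\alpha$ and the step of each with $\sigma\ge\beta$. These vertices are identified by computing $\pi_\alpha$ and $\pi_{\beta-}$. Narrowing preserves distances on $[\alpha,\beta]$, policies on $[\alpha,\beta)$, and switching values in $(\alpha,\beta)$. The same is true if only some of these edges are deleted.

**Search procedure.** We are given a test that fails at $\alpha$ and holds at $\beta$. Narrow to $(\alpha,\beta)$ and drop the closed vertices, except for $O(1)$ that we may wish to keep. While open vertices remain:

1. Choose an open vertex uniformly at random and compute its switching value $\rho$.
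2. Set $\beta=\rho$ if the test holds at $\rho$, and $\alpha=\rho$ otherwise.
3. Narrow, and drop closed vertices as before.

At the end the test still fails at $\alpha$ and holds at $\beta$, and the policy is constant on $[\alpha,\beta)$.

The analysis is that of randomized selection. Let round $i\ge0$ start with $u_i$ open vertices. A choice of rank $j$ leaves at most $\max(j-1,u_i-j)$ of them. So, whether or not the test is monotone,
$$\mathbb E\,u_i\le(3/4)^iu_0,\qquad\mathbb E\sum_iu_i\le4u_0.\tag{12}$$

### C. The Huffman Ladder

**Definition 4.** The *Huffman ladder* has vertices $0,\dots,2n-2$. Each $k\ge1$ has a step of cost $H_{k+1}-H_k$ and a link to $g(k)=2\gamma(k)$ that costs only the charge $\lambda$. For this ladder and $\lambda\ge0$, put
$$\Psi(\lambda)=h_\lambda\bigl(2n-2,z(\lambda)\bigr)+r(\lambda).$$

**Theorem 2.** $|K(\lambda)-\Psi(\lambda)|\le14$ for all $\lambda\ge0$.

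*Proof.* Both functions are right-continuous step functions. Excluding finitely many $\lambda$, we may assume that $m$, $z$, and $\hat\gamma$ are constant near $\lambda$. If $z=2n-2$, then $\Psi=r\le K\le r+11$ by Lemmas 1 and 2. So let $z<2n-2$.

Put $e(k)=\hat G(k)-G(k)$. For $k>z$, relations (4)–(6) give
$$e(k)\le e(k-1)+H_{k+1}-H_k,\qquad e(k)\le e(2\gamma(k))+\lambda.\tag{13}$$
If $\hat\gamma(k)=\gamma(k)$, the second inequality is tight. If $\hat\gamma(k)<\gamma(k)$, the first $k$ raised items include a leaf that is not among the first $k$ original items. Then $\hat H_k\ge H_{k+1}$, so the first inequality is tight.

Let $P$ be the descent from $2n-2$ that links in the former case and steps in the latter. By (13), it is shortest between its endpoints for all charges near $\lambda$, so it is $\lambda$-minimal. By Lemma 5(a) and (11), its number of links $J$ is within $2$ of $h_\lambda(2n-2,z)$. Its last vertex $w$ lies between $2\gamma(z)$ and $z$. Differentiating the tight relations with respect to $\lambda$ gives
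$$e'(2n-2)=J+e'(w).$$

For $k\ge1$, unfolding (4) writes $\hat G(k)$ as a sum of $d(k)$ values of $\hat S$. All but the last have derivative $1$, by (5). The last has derivative in $(0,1]$, since $dt/d\lambda=1/m$. Thus $d(k)-1<e'(k)\le d(k)$.

Lemma 2 now gives $r<e'(w)\le r+11$, and Lemma 1 gives $|K-e'(2n-2)|\le1$. The errors total at most $2+11+1$. ∎

### D. A Linear-Time Algorithm

**Theorem 3.** Given $n$ sorted positive real weights and any $L\ge\lceil\log_2n\rceil$, an optimal binary prefix code with lengths at most $L$ can be found in $O(n)$ expected time and $O(n)$ space. The output is optimal for every outcome of the random choices.

*Proof.* We may assume $K(0)>L$, and must find $\lambda^*\in(0,nW]$ as in (3).

Build the Huffman ladder in linear time [2]. The value $m$ changes at the points $\lambda=ip_i-S(i)$. Between them, $z$ changes only where $2(\lambda+S(m))$ equals some $H_j$. One merge therefore lists the $O(n)$ intervals on which $m$ and $z$ are constant.

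Suppose $\Psi(0)>\kappa\ge\Psi(nW)$. We show how to find $\rho$ with
$$\Psi(\rho-)>\kappa\ge\Psi(\rho).\tag{14}$$
Run the search procedure from $(0,nW)$ with the test $\Psi\le\kappa$. Whenever a vertex is dropped, record the first vertex still listed on its forced path and the number of links up to there. In round $i$, the test needs one pass through the digest, a binary search for $m$ and $z$, and $O(i+1)$ records to recover $h_\lambda(2n-2)$ and $h_\lambda(z)$. Round $i$ occurs with probability at most $2n(3/4)^i$. By Theorem 1 and (12), the expected time is $O(n)+O(\log^2n)$.

On the final interval $[\alpha,\beta)$ the policy is constant. Computing all its link counts and scanning the list of intervals yields (14) in $O(n)$ more time.

Let $\rho_1$ be the result for $\kappa=L+14$, or $0$ if $\Psi(0)\le L+14$. Let $\rho_2$ be the result for $\kappa=L-14$, or $nW$ if $\Psi(nW)>L-14$. In each case Theorem 2 supplies the other endpoint condition. It also gives
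$$\rho_1\le\lambda^*\le\rho_2,\qquad L-28<K(\lambda)\le L+28\quad\text{on }[\rho_1,\rho_2).$$

So $F$ has at most $56$ linear pieces on $[\rho_1,\rho_2]$. All of them are found with $O(1)$ evaluations by the method of Eisner and Severance [20]: intersect the two end tangents, evaluate $F$ there, and recurse on both sides if $F$ lies below the intersection. This identifies $\lambda^*$. Splicing then gives the path, from which the lengths follow in linear time. ∎

## V. Lower Bounds

### A. Generalized Quasiarithmetic Penalties

Both lower bounds perturb an instance with many optimal codes. Let
$$(p_1,p_2,p_3,p_4,\dots)=(1,2,2,4,8,16,\dots),\qquad\varphi(l)=3\bigl((4/3)^l-1\bigr).$$
Then $c_l=(4/3)^{l-1}$, and $S(y)=1+2^{y-1}$ for $y\ge2$. Call $j_l=x_{l-1}-x_l$ the $l$th *move* of a tree. It counts the internal nodes at depth $l-1$, and $y_l=x_{l-1}+j_l$. With $U(x)=3(2^x-1)$,
$$S(x+j)+\tfrac43U(x-j)-U(x)=2^x(2^{j-1}+2^{2-j}-3).$$
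The right side is $0$ for $j\in\{1,2\}$ and exceeds $1$ for $j\ge3$.

Every sequence of ones and twos that starts with $1$ and sums to $n-1$ is the move sequence of a full tree. Telescoping in (1) shows that these trees, which we call *thin*, are all optimal. Every other tree costs at least $1$ more.

**Theorem 4.** An algorithm that minimizes all convex, differentially monotonic penalties, given access to $f$ by evaluations, needs $\Omega(n^2)$ evaluations. This holds in expectation even if the algorithm may err with probability $1/3$.

*Proof.* Let $2\le l\le n/2-1$. The first $l-1$ moves of a thin tree can have any sum $J\in[l-1,2l-3]$. If the next two moves are ones, symbol $i=n-J\ge5$ has length $l$. This gives $n^2/8-O(n)$ pairs $(i,l)$, each realized by some optimal code for $f(l,p)=p\varphi(l)$.

For each pair, define a variant of $f$ by subtracting a small smooth bump at $(l,p_i)$, with disjoint supports for different pairs. The derivatives $f_l$, $f_{ll}$, and $f_{lp}$ are positive near that point. A small enough bump therefore keeps $f$ increasing, convex, and differentially monotonic. Every optimal code for the variant has $l_i=l$.

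Suppose the algorithm makes $o(n^2)$ expected evaluations on the unperturbed input. Its output realizes at most $n$ pairs. So there is a pair that, with probability $1-o(1)$, is not realized and has no evaluation in its bump. On that variant the algorithm errs with probability $1-o(1)$. ∎

### B. Campbell's Penalties

Campbell's problem has only $O(n)$ input numbers, so a different argument is needed. *Orthogonal Vectors* asks whether two sets of $M$ vectors in $\{0,1\}^D$ contain an orthogonal pair, one vector from each set.

**Theorem 5.** Suppose Campbell's problem, with sorted weights and a tabulated convex $\varphi$, can be solved in $O(n^{2-\epsilon})$ unit-cost operations for some $0<\epsilon\le1$. Then Orthogonal Vectors can be solved in $O((MD+D^2)^{2-\epsilon})$ such operations.

On a word RAM, such a bound for Orthogonal Vectors would refute the Strong Exponential Time Hypothesis [21]. Our reduction uses numbers of $O(n)$ bits, so the hardness assumption must here be made for the unit-cost model.

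*Proof.* Consider a *command string* over $\{1,2,*\}$ and a set of *marked* nonnegative integers. A walk starts at $0$ and advances by $1$ or $2$ for each command, where $*$ permits either. It is *valid* if it obeys all commands and never advances by $2$ from a marked position.

*From vectors to walks.* Let the vectors be $\mathbf a_0,\dots,\mathbf a_{M-1}$ and $\mathbf b_1,\dots,\mathbf b_M$, and let $T=4D+8$. Residues are modulo $T$. For every $i\ge0$, mark $iT+1$ and $iT+2D+3$. For $1\le j\le D$, also mark $iT+2j+1$ if coordinate $j$ of $\mathbf a_{i\bmod M}$ is $1$. All marks have odd residues between $1$ and $2D+3$.

For $1\le\rho<T$, let $e_\rho$ be the residue of $1-\rho$ if $\rho\le T/2$, and of $2D+3-\rho$ otherwise. Residue $e_\rho$ is never marked, and residue $e_\rho+\rho$ always is. Let SYNC be the concatenation of the words $1^{e_\rho}\,2\,1^{2T-2-e_\rho}$ over all $\rho$. A walk survives SYNC exactly when it enters at residue $0$, and it then leaves at residue $0$.

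The word TEST$(\mathbf b)$ starts with $11$. For each coordinate of $\mathbf b$ it continues with $2$ if the coordinate is $1$, and with $11$ otherwise. It is padded with ones to a total advance of $T-1$, and ends with $*$. Its effect is as follows.

- A walk entering at an even residue survives until the $*$.
- A walk entering at $iT+1$ does so exactly when $\mathbf a_{i\bmod M}$ and $\mathbf b$ are orthogonal.
- The walk leaves at its entering residue or the next one. Both are possible for a surviving walk that entered at residue $0$ or $1$.

The command string is
$$*^{MT}\ \mathrm{SYNC}\ \mathrm{TEST}(\mathbf 0)\ \mathrm{TEST}(\mathbf b_1)\cdots\mathrm{TEST}(\mathbf b_M)\ 1^{T-2}\ \mathrm{SYNC}.$$
Its length is $R=O(MD+D^2)$. A valid walk enters the first test at residue $0$ and leaves the last at residue $2$. It therefore enters some TEST$(\mathbf b_j)$ at residue $1$, which exhibits an orthogonal pair.

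Conversely, by taking its twos first, a walk can end the opening wildcards at any of $MT,(M+1)T,\dots,2MT$. It can thus align any chosen $\mathbf a_i$ with TEST$(\mathbf b_j)$, and can enter that test, and no other, at residue $1$. So a valid walk exists exactly when an orthogonal pair does.

*From walks to codes.* Take the instance of Section V-A with $n=2R+4$. View moves $2,\dots,R+1$ of a thin tree as a walk, with $x$ standing for position $n-2-x$. We define two perturbations.

Set $V(0)=0$ and $\tilde S(y)=0$ for $y\le3$. For increasing $x$, define
$$V(x)=\tilde S(x+1)+\tfrac43V(x-1)\qquad(1\le x\le n-1),$$
$$\tilde S(x+2)=V(x)-\tfrac43V(x-2)+[x\text{ is marked}]\qquad(2\le x\le n-2).$$
For a thin tree, $\sum_lc_l\tilde S(y_l)$ telescopes to $V(n-1)$, plus $c_l$ for each move $j_l=2$ made from a marked position.

Next let $\theta_l$ be $1$, $-1$, or $0$ as the command for move $l$ is $1$, $2$, or $*$. Set $\omega_{R+1}=0$, and for $l=R+1,\dots,2$ put
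$$\tilde c_l=\theta_l+\omega_l/4,\qquad\omega_{l-1}=\min(\tilde c_l+\omega_l/2,\ 2\tilde c_l+\omega_l/4).$$
All other $\tilde c_l$ are $0$. For $j\in\{1,2\}$, the quantity
$$\tilde c_l2^{x+j-1}+\omega_l2^{x-j}-\omega_{l-1}2^x$$
is $0$ if $j$ obeys the command and $2^x$ if it does not. So for a thin tree, $\sum_l\tilde c_lS(y_l)$ is a constant, plus at least $1$ for each disobeyed command.

Now use prefix sums $S+\varepsilon\tilde S$ and cost increments $c_l+\varepsilon\tilde c_l$. All the quantities defined have magnitude $2^{O(n)}$. Take $\varepsilon=2^{-Cn}$ for a large constant $C$. The weights stay positive and sorted, and the increments stay positive and increasing.

By (1), an optimal tree is then thin and minimizes the coefficient of $\varepsilon$. That coefficient is a constant plus the penalties just described. A valid walk, continued by ones, incurs no penalty. So the optimal tree gives a valid walk whenever one exists. Building the instance and checking the output take $O(n)$ operations. ∎

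## VI. Conclusion

With randomization, a length limit adds only a constant factor to the time needed for Huffman coding. Arbitrary convex penalties, by contrast, can require the quadratic time of Baer's algorithm.

The constants in the Appendix are very large, so Theorem 3 is an asymptotic result rather than a practical replacement for Package-Merge. We do not know whether linear time is possible deterministically for arbitrary real weights. Our lower bounds also let the cost function vary with the input. They leave open the complexity of fixed penalties, such as the quadratic penalty and the length-limited exponential penalty of [4].

## Appendix: The Switching Algorithm

We prove Theorem 1. The idea is to divide the ladder into many groups and solve a few randomly chosen problems inside single groups. After the answers are compared with the value sought, almost every vertex is either closed or lies in a range where all paths use nearly the same number of links. Ranges of the second kind are handled by dynamic programming, which leaves little for the recursion.

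### A. Brackets

The *truncation* of a ladder at $z$ deletes the link of each open vertex at or below $z$. Primes now refer to the truncation. Note that $h'_\lambda(z)$ does not depend on $\lambda$.

**Definition 5.** Let $x>z$ be open and $z\le c\le x$. The *bracket* of $(x,c,z)$ consists of $\mu=\sigma'(x)$ and
$$\mu^-=\inf\{\lambda:h'_\lambda(c)\le h'_{\mu-}(c)+3\},\qquad\mu^+=\inf\{\lambda:h'_\lambda(c)\le h'_\mu(c)-4\}.$$
These values may be infinite, and $\mu^-\le\mu\le\mu^+$.

**Lemma 6.** In the untruncated ladder, $\mu^-\le\sigma(x)\le\mu^+$. On each of $[\mu^-,\mu)$ and $[\mu,\mu^+)$, the value $h_\lambda(c,z)$ varies by at most $7$.

*Proof.* Let $\ell_\lambda$ and $\ell'_\lambda$ be the depths of the policy descents from $x$ in the two ladders.

Suppose $x$ links at a finite $\lambda=\mu^+$. In the truncation it steps at $\mu$, so Lemma 5 gives $\ell'_\lambda\ge\ell_\lambda-1\ge\ell'_\mu-1$. By (11), $h'_\mu(x)-h'_\lambda(x)\le2$. By (10), $h'_\mu(c)-h'_\lambda(c)\le3$, contrary to the definition of $\mu^+$.

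Suppose $x$ steps at some $\lambda<\mu^-$. In the truncation it links at $\mu-$, so $\ell'_{\mu-}\ge\ell_\lambda\ge\ell'_\lambda-1$. In the same way $h'_\lambda(c)-h'_{\mu-}(c)\le3$, contrary to $\lambda<\mu^-$.

Finally, $h'_\lambda(c,z)$ varies by at most $3$ on each interval. It is within $2$ of $h_\lambda(c,z)$, by Lemma 5(a) and (11). ∎

Once $\mu$ is known, each of $\mu^\pm$ takes one run of the search procedure on vertices $0,\dots,c$ of the truncation, with $c$ kept listed. Use the defining inequality as the test. Infinite answers are detected at $\pm\infty$, and otherwise the answer is the final right endpoint.

### B. The Procedure

Let $q$ be the given vertex. Discard the vertices above it, and let $u$ count the open vertices that remain. Set $s=300$ and $B=30000$. If $u\le B$, enumerate all policies.

Otherwise divide the open vertices below $q$ into $B$ consecutive nonempty groups, each of size at most $2u/B$. Let $z_j$ be the highest vertex of group $j$, and let $z_0=0$. These vertices all stay in our digest; searches work on copies.

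After checking that $\sigma(q)$ is finite, we maintain $\alpha<\sigma(q)<\beta$, starting from $(-\infty,\infty)$. To *probe* a value $\rho\in(\alpha,\beta)$, compute $\pi_\rho$ and $\pi_{\rho-}$ in $O(u)$ time. Stop if $\sigma(q)=\rho$, and otherwise replace $\alpha$ or $\beta$ by $\rho$. Probes outside the interval are skipped. For the current interval, write
$$\Delta(c,z)=h_\alpha(c,z)-h_{\beta-}(c,z).$$

We also keep a *table* for each of the two edges of $q$. At *height* $c\le z_B$, it concerns paths that start with that edge and stop at their first listed vertex $v\le c$. For each $v$ and each attainable number of links, it stores the least uncharged cost. At height $z_B$ each table has one entry.

To lower the height past a listed vertex, push its entries along its edges and keep the minima. Dropping a closed vertex is the same operation. The tables and the distances of the listed vertices $v\le c$ determine $\Phi_q(\lambda)$. This remains so when further edges are deleted at or below $c$.

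**Phase 1.** Draw $s$ open vertices below $q$, independently and uniformly. For a drawn vertex $x$ in group $j$, compute the bracket of $(x,x,z_{j-1})$ by one recursive call and two searches. Probe all these values, and narrow to $(\alpha,\beta)$. Let $w_j$ be the highest open vertex $x$ of group $j$ with $\Delta(x,z_{j-1})\le7$, or $z_{j-1}$ if there is none. Let $n_j$ count the open vertices in $(w_j,z_j]$.

**Phase 2.** For $j=B,\dots,1$, with the tables at height $z_j$:

1. Compute the bracket of $(q,z_j,w_j)$ in the current ladder. To find $\mu$, search on vertices $0,\dots,z_j$ of the truncation, of which at most $n_j$ are open. Use the test $\Phi'_q\ge0$, evaluated with copies of the tables. When the search ends, these copies give $\Phi'_q$ explicitly on the final interval, and hence give $\mu$. Two more searches give $\mu^\pm$.
2. Probe the three values, and narrow the vertices at or below $z_j$.
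3. Lower the tables to height $z_{j-1}$.

At height $0$ the tables express $\Phi_q$ as a difference of two minima of linear functions, from which we read off $\sigma(q)$. Narrowing never changes $\sigma(q)$, so the answer is always correct.

### C. Analysis

**Lemma 7.** $\mathbb E\sum_jn_j\le6u/(s+1)$, where the sum is taken as $0$ if Phase 1 stops.

*Proof.* Associate with every originally open vertex $x<q$ its Phase 1 bracket, whether or not $x$ was drawn. Call $x$ *unresolved* if one of its three values lies in $(\alpha,\beta)$ after Phase 1.

Fix one of the three kinds of value and one side of $\sigma(q)$, counting equality with the upper side. Order the vertices on that side by distance from $\sigma(q)$. The $i$th value can lie in $(\alpha,\beta)$ only if none of the first $i$ vertices was drawn. This has probability at most $(1-i/u)^s$, and these bounds sum to at most $u/(s+1)$. The expected number of unresolved vertices is thus at most $6u/(s+1)$.

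Now let $x$ in group $j$ be resolved and still open, so that $\alpha<\sigma(x)<\beta$. By Lemma 6, $[\alpha,\beta)$ lies in one of the two intervals of its bracket, and $\Delta(x,z_{j-1})\le7$. Hence $x\le w_j$. So every vertex counted by $n_j$ is unresolved. ∎

**Lemma 8.** Each table, including each copy, always has at most $19B+2$ entries per listed vertex.

*Proof.* Consider iteration $j$ of Phase 2, after step 2. Lemma 6 gives $\Delta(z_j,w_j)\le7$. After Phase 1 we had $\Delta(w_j,z_{j-1})\le7$. By (10), passing to a subinterval raises this by at most $2$. Hence $\Delta(z_j,z_{j-1})\le16$. By (10) again, $\Delta(z_j,c)\le17$ for all $z_{j-1}\le c\le z_j$.

Every remaining edge out of a vertex at or below $z_j$ now belongs to $\pi_\alpha$ or $\pi_{\beta-}$. Take any path from $q$ to a vertex at or below $c$. By Lemma 4 and (9), the number of its links that start in $(c,z_j]$ lies between $h_{\beta-}(z_j,c)-1$ and $h_\alpha(z_j,c)+1$. This interval has length at most $19$. Edges are never added, so the bound persists.

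A path counted by a table at height $c$ is forced until it reaches $z_B$ or below. Its number of links then varies by at most $19$ in each of at most $B$ ranges. From its first vertex $v'\le c$ to its endpoint $v$ it is forced again, and uses $h_\pi(v')-h_\pi(v)$ links for any fixed policy $\pi$. By (9), this varies by at most one for given $v$. ∎

*Proof of Theorem 1.* We show by induction on $u$ that the expected time is at most $Au$ for a constant $A$.

By Lemma 8, each table operation takes constant time per listed vertex. The probes, narrowings, copying, and lowering therefore take $O(u)$ time in total. Within a search, a round with $u_i$ open vertices takes $O(u_i)$ time apart from its recursive call. The implied constants depend on $B$ and $s$ but not on $A$.

Every recursive call involves at most $2u/B<u$ open vertices. By (12), the recursive calls of a search on $u'$ open vertices take expected time at most $4Au'$. Each bracket needs three searches, or two searches and one recursive call. With Lemma 7, the total expected time is at most
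$$12A\left(\frac{2su}{B}+\frac{6u}{s+1}\right)+O(u)\le\frac{Au}{2}+O(u).$$
This is at most $Au$ when $A$ is large enough. Each level of the recursion uses space linear in its size, and the sizes decrease geometrically, so the space is $O(u)$. ∎
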